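\documentclass[11pt,oneside,a4paper]{article}
\usepackage[left=2.5cm,right=2.5cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{mathptmx}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
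\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\om}{\underline{\omega}}

\begin{document}

\title{CM cycles of small degree and Selmer groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix an even weight larger than two and a prime $p\geq 5$ of good reduction. We prove that the $p$-adic Abel--Jacobi map of a Kuga--Sato variety over a modular or Shimura curve is injective on combinations of CM cycles above canonical lifts, as long as the number of fibres involved is less than an explicit multiple of the volume of the curve. Combined with Kolyvagin's method, this shows, for $p$ larger than the weight, that at least $N^{2/3-o(1)}$ newforms of level $N$ have a Selmer group of rank one which is spanned by an algebraic cycle. Here $N$ is square-free with an even number of prime factors, or a prime not congruent to $1$ modulo $p$. No assumption is made on ordinarity, residual representations or height pairings.
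\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

Let $f$ be a newform of even weight whose $L$-series has sign $-1$. The conjectures of Beilinson, Bloch and Kato predict that the Selmer group of $f$ is spanned by Abel--Jacobi images of algebraic cycles, and that its rank is the central order of vanishing of the $L$-series. For almost all $f$ this rank is expected to be one.

In this note we prove that many newforms of a given weight and level have Selmer rank one at a prescribed prime, with the Selmer group spanned by a CM cycle. We deduce this from an injectivity theorem for the $p$-adic Abel--Jacobi map.

We begin with what is known. In weight $2$, the Gross--Zagier formula turns a simple zero of the $L$-series into a Heegner point of infinite order. By the Mordell--Weil theorem its Kummer class is non-zero for every $p$, and Kolyvagin's method then determines the Selmer group. Analytic non-vanishing results can therefore be transferred to Selmer groups. In this way Kowalski and Michel \cite{KM} obtain rank one for a positive proportion of the newforms of prime level.

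In higher weight, Zhang \cite{Zhang} proved a Gross--Zagier formula for CM cycles (see \cite{Du} for recent refinements, and \cite{Disegni} for the $p$-adic formula). Kolyvagin's method was extended by Nekov\'a\v r \cite{Nek92} over modular curves and by Elias and de Vera-Piquero \cite{EdV} over Shimura curves. Their theorems assume that the $p$-adic Abel--Jacobi image of a CM cycle is non-zero. No analogue of the Mordell--Weil theorem is available, and the Abel--Jacobi map is not known to be injective, so this assumption does not follow from the non-vanishing of a derivative. The difficulty is pointed out in \cite[Section 4.2]{EdV}, and injectivity is still a hypothesis in recent work such as \cite{Vigni}.

The assumption has been verified in some $p$-adic or anticyclotomic families: for twists by characters of large prime power conductor \cite{Burungale, CH}, and along Hida families \cite{Howard, Castella}. There are also converse theorems, which start from a form already known to have Selmer rank one \cite{LV, Wang}. These results do not count the forms of fixed weight and large level, prime to $p$, that have Selmer rank one over $\QQ$. We know of no earlier lower bound for their number which grows like a power of the level.

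\vspace{0.2cm}

We now state our results. Write the weight as $k=2r+2\geq 4$, let $p$ be a prime, and fix embeddings of $\bar\QQ$ into $\CC$ and $\bar\QQ_p$. Each normalized newform $f\in S_k(\Gamma_0(N))$ then has a self-dual Galois representation $V_f$ of dimension $2$ over $\bar\QQ_p$, with Bloch--Kato Selmer group $\HH^1_{\mathtt f}(\QQ,V_f)$. We say that $(N,p)$ is \emph{admissible} if $p>\max(3,2r)$, $p\nmid N$, and one of the following holds:
\begin{itemize}
\item[(a)] $N>1$ is square-free and has an even number of prime factors;
\item[(b)] $N$ is prime and $p\nmid N-1$.
\end{itemize}
The restrictions on $p$ are those needed to apply \cite{EdV} in case (a) and \cite{Nek92} in case (b). Let $t(N)$ denote the number of prime factors of $N$, and $\varphi$ Euler's function.

\begin{theorem}\label{thm:main}
There are absolute constants $c>0$ and $N_0$ with the following property. If $(N,p)$ is admissible, $N\geq N_0$ and $p\leq N^{1/8}$, then for at least
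\[
c\cdot 3^{-t(N)}\left(\frac{r\,\varphi(N)}{p}\right)^{2/3}
\]
newforms $f\in S_{2r+2}(\Gamma_0(N))$ the following assertions hold:
\begin{itemize}
\item[i)] the sign of the functional equation of $L(f,s)$ is $-1$;
\item[ii)] $\HH^1_{\mathtt f}(\QQ,V_f)$ has dimension $1$, and is spanned by the Abel--Jacobi image of a sum of CM cycles defined over $\QQ$;
\item[iii)] the localization map $\HH^1_{\mathtt f}(\QQ,V_f)\to \HH^1_{\mathtt f}(\QQ_p,V_f)$ is an isomorphism.
\end{itemize}
\end{theorem}

For fixed $k$ and $p$ the bound is $N^{2/3-o(1)}$, out of a total of $N^{1+o(1)}$ newforms. The CM field depends on $f$. If one fixes the field instead, as in \cite{Nek92, EdV}, we show that the hypothesis of those papers holds for at least $N^{1/2-o(1)}$ newforms (Theorem \ref{thm:fixedK}).

Both counts come from the next result. Let $X=X_{N^+,N^-}$ be the Shimura curve of discriminant $N^-$ and level $N^+$, where $N=N^+N^-$ and we allow $N^-=1$. Put
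\[
\nu=\varphi(N^-)\,N^+\prod_{q\mid N^+}(1+q^{-1}),
\]
so that the genus of $X$ is asymptotic to $\nu/12$. A CM point of $X$ is called \emph{$p$-split} if $p$ splits in its CM field and does not divide its conductor.

\begin{theorem}\label{thm:inj}
Let $r\geq 1$, let $p\geq 5$ be a prime not dividing $N$, and let $x_1,\dots,x_m$ be distinct $p$-split CM points of $X$. If
\[
m<\frac{r\nu}{6p},
\]
then the $p$-adic Abel--Jacobi images of the CM cycles above $x_1,\dots,x_m$ are linearly independent over $\QQ_p$. They remain so after localization at the chosen place above $p$.
\end{theorem}

The points may have different CM fields and arbitrarily large discriminants, and they may be isogenous. Some bound on $m$ is necessary, because any polynomial relation satisfied by a Hecke operator on $S_k$ gives a linear relation between such classes. The theorem is a higher weight counterpart of the fact that a non-zero divisor of small degree on a curve of large gonality is not principal.

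The proof is short. By the formula of Bertolini, Darmon and Prasanna \cite{BDP}, extended to Shimura curves by Brooks \cite{Brooks}, the logarithm of a CM cycle is a linear form on $S_k$ given by Coleman integration. After an Euler factor is inserted, its reduction modulo $p$ depends only on the first $p$ Taylor coefficients of the modular form at the CM point. The Riemann--Roch theorem lets us prescribe these coefficients at $m$ points at once.

Counting newforms through the linear independence of special cycles is an idea from the work of Kamienny, Merel and VanderKam in weight $2$ \cite{Kamienny, Merel, VanderKam}. Reducing logarithms of canonical lifts modulo $p$ in order to bound relations among them is an idea of Buium and Poonen \cite{BP}, who work with a fixed elliptic curve. What is new here is the use of the whole space of cusp forms on the special fibre, which takes the place of the Mordell--Weil theorem.

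We do not prove that analytic rank one implies Selmer rank one for an individual form, nor that the forms in Theorem \ref{thm:main} have analytic rank one. The exponent $2/3$ also falls short of the positive proportion known in weight $2$ (see Remark \ref{rmk:exponent}).

\section{Shimura curves and canonical lifts}\label{sec:curves}

This section fixes notation and collects the facts we need about the ordinary locus. Until the end of Section \ref{sec:cycles}, $r\geq 1$ is arbitrary and $p\geq 5$ is a prime not dividing $N$.

\subsection{General definitions}

Let $N=N^+N^-$ with $\gcd(N^+,N^-)=1$ and $N^-$ a square-free product of an even number of primes. Let $\mathcal R$ be an Eichler order of level $N^+$ in the quaternion algebra of discriminant $N^-$, and let $X/\QQ$ be the associated Shimura curve, which classifies abelian surfaces with quaternionic multiplication (QM) \cite[Section 2]{EdV}. If $N^-=1$, then $X=X_0(N)$ and the surfaces are products of two isogenous elliptic curves. Sheaves, cohomology groups and modular forms on $X$ are always those of the moduli stack. Thus they are computed by taking invariants on a fine Galois cover.

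Choose a prime $M\geq 5$ not dividing $Np$, and let $Y$ be the curve of discriminant $N^-$ with level structure of type $\Gamma_1(MN^+)$. Away from the cusps it is a fine moduli space, with universal surface $\pi:\mathcal A\to Y$. It has a smooth projective model over $\ZZ_p$ with geometrically connected fibres \cite{Buzzard}. We write $\mathrm{pr}:Y\to X$ for the forgetful map and $d$ for its degree as a map of curves.

A rank one idempotent $e\in\mathcal R\otimes\ZZ_p\simeq \mathrm M_2(\ZZ_p)$, chosen as in \cite{Brooks}, cuts out the sheaves
\[
\mathbb H=eR^1\pi_*\QQ_p,\qquad \mathcal H=e\,\mathcal H^1_{\mathrm{dR}}(\mathcal A/Y),\qquad \om=e\,\pi_*\Omega^1_{\mathcal A/Y}\subseteq\mathcal H,
\]
of ranks $2$, $2$ and $1$. The first two carry perfect alternating pairings $\langle\,,\rangle$. Put $\LL=\Sym^{2r}\mathbb H$ and $\mathcal L=\Sym^{2r}\mathcal H$, with the induced pairings, and let $\nabla$ be the Gauss--Manin connection. The sheaf $\LL$ is isomorphic to the sheaf $\LL_{2r}$ of \cite{EdV}.

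The Kodaira--Spencer map identifies $\om^2$ with $\Omega^1_Y(\text{cusps})$. Since $X$ has hyperbolic area $\pi\nu/3$, the Gauss--Bonnet formula gives
\begin{equation}\label{eq:degree}
\deg\om^{2r}=\frac{r\,d\,\nu}{6}.
\end{equation}

\subsection{Serre--Tate coordinates}\label{sec:ST}

Let $W=W(\bar\FF_p)$, with Frobenius automorphism $\sigma$. Let $Y^{\ord}$ be the union of the ordinary non-cuspidal residue discs of $Y$. Over $Y^{\ord}$ one has the unit root splitting $\mathcal H=\om\oplus\mathcal U$, which is respected by all isogenies of QM surfaces. Division by the canonical subgroup defines a lift $\phi:Y^{\ord}\to Y^{\ord}$ of Frobenius.

Consider an ordinary non-cuspidal point of $Y(\bar\FF_p)$, with underlying surface $A$, and choose a generator of the $p$-adic Tate module of $eA[p^\infty]$. We use the following facts from \cite{Katz}; see \cite[Section 4]{Brooks} for QM surfaces.
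\begin{itemize}
\item[(ST1)] The completed local ring of $Y_W$ at this point is $W[[T]]$, where $1+T$ is the Serre--Tate parameter. The point $T=0$ is the canonical lift.
\item[(ST2)] Over $W[[T]]$ the bundle $\om$ has a basis $\omega_{\can}$ whose square corresponds to $dT/(1+T)$. If $\theta=(1+T)\frac{d}{dT}$, then $\eta_{\can}=\nabla(\theta)\omega_{\can}$ is a horizontal basis of $\mathcal U$, and $\langle\omega_{\can},\eta_{\can}\rangle=1$.
\item[(ST3)] Another choice of generator replaces the pair $(1+T,\omega_{\can})$ by $((1+T)^{a^2},a\,\omega_{\can})$ for some $a\in\ZZ_p^\times$.
\item[(ST4)] For compatible choices of generators, $\phi$ is given by $1+T\mapsto(1+T)^p$.
\end{itemize}
If $y$ is a canonical lift and $\zeta^p=1$, we let $y_\zeta$ be the point $T=\zeta-1$ in the residue disc of $y$. By (ST4) these are the $p$ preimages of $\phi(y)$. Hence, up to diamond operators, the Hecke correspondence $T_p$ satisfies
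\begin{equation}\label{eq:Tp}
T_p(\phi(y))=\phi^2(y)+\sum_{\zeta^p=1}y_\zeta .
\end{equation}

\subsection{CM points}

A CM point of $X$ or $Y$ is a point at which the endomorphisms commuting with the QM form an order $\mathcal O$ in an imaginary quadratic field $K$. We embed $K$ in $\bar\QQ$ through its action on differentials.

\begin{lemma}\label{lem:can}
A $p$-split CM point $y$ of $Y$ is the canonical lift of its reduction. In particular, it is defined over a finite unramified extension of $\QQ_p$, distinct $p$-split CM points of $Y$ have distinct reductions, and $\mathrm{pr}(\phi(y))=\sigma(\mathrm{pr}(y))$.
\end{lemma}
\begin{proof}
The surface $\mathcal A_y$ has good reduction, which is ordinary because $p$ splits in $K$. The ring $\mathcal O\otimes\ZZ_p=\ZZ_p\times\ZZ_p$ acts on $e\mathcal A_y[p^\infty]$, and its idempotents split the connected--\'etale sequence. This characterizes the canonical lift. Finally, $\phi(y)$ and $\sigma(y)$ are canonical lifts, and their underlying QM surfaces both reduce to the Frobenius twist of the reduction of $\mathcal A_y$.
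\end{proof}

\section{Modular forms and $p$-adic measures}\label{sec:forms}

Here we attach to each canonical lift a linear form on the space of cusp forms, and prove that a small number of these are linearly independent. Algebraic cycles play no role yet.

\subsection{Modular forms and Galois representations}

For a $\ZZ_p$-algebra $E$, the cusp forms of weight $k=2r+2$ on $Y$ are the elements of
\[
S_k(Y,E)=\HH^0(Y_E,\Omega^1\otimes\om^{2r}).
\]
A form $g$ may be viewed as an $\mathcal L$-valued differential, which we denote by $\omega_g$. For a subfield $E\supseteq\QQ_p$ of $\CC_p$, the forms that do not depend on the auxiliary level structure make up the subspace $S_k(X,E)=S_k(X,\QQ_p)\otimes E$. Summing over all auxiliary level structures defines a trace map $\Tr:S_k(Y,E)\to S_k(X,E)$.

On the Galois side, let
\[
J=\HH^1_{\mathrm{et}}(X\times\bar\QQ,\LL)(r+1),
\]
where we take parabolic cohomology if $N^-=1$. The representation $J$ is crystalline at $p$ and pure of weight $-1$, and $J\simeq J^\vee(1)$. By the Jacquet--Langlands correspondence, each newform $f$ of level $N$ determines a line in $S_k(X,\bar\QQ_p)$, and we write $f$ also for a generator of this line. The $f$-isotypical component of $J\otimes\bar\QQ_p$ is $V_f$ \cite[Section 3]{EdV}.

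\subsection{The linear form attached to a canonical lift}

Let $y\in Y(W)$ be a canonical lift and let $g\in S_k(Y,W)$. On the residue disc of $y$ we can write
\[
\omega_g=g_y(T)\,\omega_{\can}^{2r}\,\frac{dT}{1+T},\qquad g_y(T)\in W[[T]].
\]
Let $\mu_{g,y}$ be the $W$-valued measure on $\ZZ_p$ such that $g_y(T)=\int_{\ZZ_p}(1+T)^s\,d\mu_{g,y}(s)$.

\begin{definition}
We set
\[
\ell_y(g)=\int_{\ZZ_p^\times}s^{-r-1}\,d\mu_{g,y}(s)\in W,
\]
and extend $\ell_y$ linearly to $S_k(Y,\CC_p)$.
\end{definition}

The change of generator in (ST3) multiplies the measure by $a^{-k}$ and the variable $s$ by $a^{-2}$. It therefore multiplies $\ell_y(g)$ by $a^{-k}a^{2r+2}=1$, so $\ell_y$ depends only on $y$.

Serre--Tate coordinates do not involve the auxiliary level structure. Hence the restriction of $\ell_y$ to $S_k(X,\CC_p)$ depends only on $x=\mathrm{pr}(y)$, and we denote it by $\ell_x$. Let $w_x$ be the number of automorphisms of the object classified by $x$. Each point above $x$ arises from exactly $w_x$ auxiliary level structures, and so
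\begin{equation}\label{eq:trace}
\ell_x(\Tr\,g)=w_x\sum_{\mathrm{pr}(y)=x}\ell_y(g).
\end{equation}

\begin{lemma}\label{lem:jets}
If $g_y(T)\equiv\sum_{a=0}^{p-1}b_a(1+T)^a$ modulo $(p,T^p)$, with $b_a\in W$, then
\[
\ell_y(g)\equiv\sum_{a=1}^{p-1}a^{-r-1}b_a\pmod p.
\]
\end{lemma}
\begin{proof}
The ideals $(p,T^p)$ and $(p,(1+T)^p-1)$ are equal, so $\mu_{g,y}(a+p\ZZ_p)\equiv b_a\pmod p$. The integrand is constant modulo $p$ on each coset $a+p\ZZ_p$ contained in $\ZZ_p^\times$.
\end{proof}

\begin{proposition}\label{prop:RR}
Let $x_1,\dots,x_m$ be distinct $p$-split CM points of $X$, with $m<r\nu/(6p)$. Then $\ell_{x_1},\dots,\ell_{x_m}$ are linearly independent on $S_k(X,\CC_p)$.
\end{proposition}
\begin{proof}
Let $c_1,\dots,c_m\in\CC_p$ be not all zero. Let $\Sigma$ be the set of points of $Y$ above the $x_i$, so that $|\Sigma|\leq md$. For $y\in\Sigma$ above $x_i$, put $c_y=w_{x_i}c_i$. Choose $y_0\in\Sigma$ such that $|c_{y_0}|_p$ is maximal.

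By Lemma \ref{lem:can}, the points of $\Sigma$ have distinct reductions $\bar y$ on the special fibre $\bar Y=Y_{\bar\FF_p}$. Consider the divisor $D=p\sum_{y\in\Sigma}\bar y$. By \eqref{eq:degree},
\[
\deg D\leq pmd<\deg\om^{2r}.
\]
Serre duality gives
\[
\HH^1(\bar Y,\Omega^1\otimes\om^{2r}(-D))\simeq\HH^0(\bar Y,\om^{-2r}(D))^\vee=0.
\]
Thus every section of $\Omega^1\otimes\om^{2r}$ over the finite scheme $D$ extends to $\bar Y$. The same vanishing with $D=0$ shows that every section over $\bar Y$ lifts to $W$. Consequently, there is a form $g\in S_k(Y,W)$ such that, modulo $(p,T^p)$,
\[
g_{y_0}(T)\equiv 1+T\qquad\text{and}\qquad g_y(T)\equiv 0\quad\text{for all }y\in\Sigma\setminus\{y_0\}.
\]
By Lemma \ref{lem:jets}, $\ell_{y_0}(g)$ is a unit and the other $\ell_y(g)$ are divisible by $p$. By \eqref{eq:trace}, the sum
\[
\sum_{i=1}^m c_i\,\ell_{x_i}(\Tr\,g)=\sum_{y\in\Sigma}c_y\,\ell_y(g)
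\]
has absolute value $|c_{y_0}|_p$, and so it is not zero.
\end{proof}

\section{CM cycles and the $p$-adic Abel--Jacobi map}\label{sec:cycles}

In this section we express the linear forms $\ell_x$ in terms of Abel--Jacobi images and prove Theorem \ref{thm:inj}.

\subsection{CM cycles}\label{sec:CM}

Let $y$ be a $p$-split CM point of $Y$, with CM field $K$. The stalk $\mathbb H_y$ is the sum of two lines, on which $K$ acts through its two embeddings into $\QQ_p$. Let $e_1$ span the line belonging to the embedding $K\subset\bar\QQ\subset\bar\QQ_p$, let $e_2$ span the other one, and put
\[
\xi_y=\left(\frac{e_1e_2}{\langle e_1,e_2\rangle}\right)^{r}\in\LL_y(r).
\]
This vector does not depend on the choice of $e_1$ and $e_2$.

The CM cycle above $y$ is a cycle of codimension $r+1$ on the Kuga--Sato variety $\mathcal A^r$, supported on the fibre at $y$ (see \cite[Section 4.3]{EdV} and \cite{Nek92}). Its class in that fibre projects to a non-zero multiple of $\xi_y$. As we work with coefficients in $\QQ_p$, we may rescale the cycle so that its class is $\xi_y$. Its Abel--Jacobi image is then the image of $\xi_y$ under the connecting homomorphism of the Gysin sequence for $Y-\{y\}$ (see \cite[Chapter II]{Nek95} and \cite{IS}). Pushing forward to $X$, we obtain a class
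\[
\kappa(x)\in\HH^1(F,J),\qquad x=\mathrm{pr}(y),
\]
for any number field $F\supseteq K$ over which $x$ is defined. It depends only on $x$. Restriction to a finite extension of $F$ is injective, so the choice of $F$ will not matter.

We extend $\kappa$ linearly to the $\QQ_p$-vector space $\mathcal Z$ with basis the $p$-split CM points of $X$. The definition of $\xi_y$ gives two compatibilities.
\begin{itemize}
\item[(G)] For $\tau\in\Gal(\bar\QQ/\QQ)$, one has $\tau\kappa(x)=\kappa(\tau x)$ if $\tau$ is trivial on $K$, and $\tau\kappa(x)=(-1)^r\kappa(\tau x)$ otherwise. Indeed, in the second case the roles of the two lines are exchanged.
\item[(H)] If $\gcd(n,Np)=1$ and the only units of $K$ are $\pm1$, then $T_n\kappa(x)=n^r\kappa(T_nx)$. Indeed, each isogeny defining $T_n$ respects the two lines and multiplies the pairing by $n$.
\end{itemize}

Let $L$ be a finite unramified extension of $\QQ_p$ over which $y$ is defined. The localization of $\kappa(x)$ lies in $\HH^1_{\mathtt f}(L,J)$. The Bloch--Kato logarithm \cite{BK} and Poincar\'e duality give a Hecke-equivariant isomorphism
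\[
\log:\HH^1_{\mathtt f}(L,J)\stackrel{\simeq}{\longrightarrow}\Hom_{\QQ_p}(S_k(X,\QQ_p),L).
\]
We write $\lambda_x=\log\kappa(x)$, define $\lambda_z$ for $z\in\mathcal Z$ by linearity, and extend these linear forms to $S_k(X,\CC_p)$. Since $p$ splits in $K$, property (G) implies
\begin{equation}\label{eq:sigma}
\lambda_{\sigma x}(f)=\sigma(\lambda_x(f))\qquad\text{for }f\in S_k(X,\QQ_p).
\end{equation}

\subsection{Coleman primitives}

Let $\omega$ and $\eta$ be local bases of $\om$ and $\mathcal U$ over $Y^{\ord}$ with $\langle\omega,\eta\rangle=1$. The section
\[
\xi=(\omega\eta)^r
\]
of $\mathcal L$ does not depend on them. At a $p$-split CM point $y$, the lines $\om_y$ and $\mathcal U_y$ are the two eigenlines of $K$. Hence $\xi(y)$ corresponds to $\xi_y$ under the de Rham comparison isomorphism.

On sections of $\mathcal L$ and of $\mathcal L\otimes\Omega^1$ over $Y^{\ord}$, the operator $T_p$ is the sum of the pull-backs along $p+1$ isogenies. Write $T_p=\Phi+U$, where $\Phi$ is the term of the canonical subgroup and $U$ is the sum of the remaining $p$ terms. Both operators commute with $\nabla$ and preserve overconvergent sections. A non-canonical isogeny followed by the canonical one is multiplication by $p$, which acts on $\mathcal L$ as $p^{2r}$. Therefore
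\begin{equation}\label{eq:UPhi}
U\Phi=p^{k-1}
\end{equation}
on sections fixed by the diamond operators.

We need three known results. The first two are from Coleman's theory of integration \cite{Coleman}, as recalled in \cite[Section 3]{BDP} and \cite[Section 7]{Brooks}.
\begin{itemize}
\item[(C1)] The overconvergent de Rham complex of $\mathcal L$ on $Y^{\ord}$ has $\HH^0=0$ and finite-dimensional $\HH^1$.
\item[(C2)] Every $g\in S_k(Y,\bar\QQ_p)$ has a unique Coleman primitive $F_g$. This is a section of $\mathcal L$, analytic on each residue disc of $Y^{\ord}$, such that $\nabla F_g=\omega_g$ and $P(\Phi)F_g$ is overconvergent whenever $P$ is a polynomial for which $P(\Phi)$ kills the class of $\omega_g$.
\item[(C3)] For a $p$-split CM point $y$ above $x$, and $f\in S_k(X,\bar\QQ_p)$, one has
\[
\lambda_x(f)=\langle F_f(y),\xi(y)\rangle,
\]
up to a sign which depends only on conventions and which we absorb into $\log$.
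\end{itemize}
Statement (C3) is the Abel--Jacobi formula of \cite[Proposition 3.21]{BDP} and \cite[Section 7]{Brooks}. These references treat the generalized cycle above $y$, that is, they compute the connecting homomorphism of the Gysin sequence on the whole stalk at $y$. We use only its value on $\xi_y$.

The following identity is also essentially contained in \cite{BDP, Brooks}. We give a proof because we need it for all forms on $X$, and at each CM point separately.

\begin{proposition}\label{prop:euler}
There is a constant $c_r\in\QQ^\times$ such that, for every $p$-split CM point $x$ and every $f\in S_k(X,\CC_p)$,
\[
c_r\,\ell_x(f)=\lambda_x(f)-p^{-r-1}\lambda_{\sigma x}(T_pf)+p^{-1}\lambda_{\sigma^2x}(f).
\]
\end{proposition}
\begin{proof}
The operator $T_p$ is diagonalizable on $S_k(X,\bar\QQ_p)$, so we may assume that $f$ lies in this space and that $T_pf=a_pf$. Put $F=F_f$. By uniqueness, $F$ is fixed by the diamond operators.

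We first show that $T_pF=a_pF$. Let $P(\Phi)=1-a_pp^{1-k}\Phi+p^{1-k}\Phi^2$. By \eqref{eq:UPhi},
\[
UP(\Phi)=U-a_p+\Phi=T_p-a_p.
\]
On the diamond-invariant part of the finite-dimensional space $\HH^1$ of (C1), the operator $U$ is invertible, again by \eqref{eq:UPhi}. Hence $P(\Phi)$ kills the class of $\omega_f$. By (C2), the section $(T_p-a_p)F=UP(\Phi)F$ is overconvergent. It is horizontal because $(T_p-a_p)\omega_f=0$, so it vanishes by (C1).

Next consider the function $G=\langle F,\xi\rangle$ on $Y^{\ord}$. Let $\psi$ be one of the isogenies defining $T_p$. It respects $\om$ and $\mathcal U$ and multiplies the pairing on $\mathcal H$ by $p$. Thus $\psi^*\xi=p^r\xi$, and $\langle\psi^*F,\xi\rangle=p^{-r}\langle\psi^*F,\psi^*\xi\rangle=p^r\langle F,\xi\rangle$, where the last pairing is taken at the target of $\psi$. Let $y$ be a point above $x$. Evaluating $T_pF=a_pF$ at $\phi(y)$ and using \eqref{eq:Tp}, we find
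\[
a_p\,G(\phi(y))=p^r\Big(G(\phi^2(y))+\sum_{\zeta^p=1}G(y_\zeta)\Big).
\]
This can be rewritten as
\begin{equation}\label{eq:depletion}
G(y)-a_pp^{-r-1}G(\phi(y))+p^{-1}G(\phi^2(y))=G(y)-\frac1p\sum_{\zeta^p=1}G(y_\zeta).
\end{equation}
By (C3) and Lemma \ref{lem:can}, the left side of \eqref{eq:depletion} is the right side of the asserted identity.

The right side of \eqref{eq:depletion} involves only the residue disc of $y$. On this disc write
\[
F=\sum_{i=0}^{2r}F_i(T)\,\omega_{\can}^{2r-i}\eta_{\can}^{i}.
\]
By (ST2), the equation $\nabla F=\omega_f$ says that $\theta F_0=f_y$ and $\theta F_i=-(2r-i+1)F_{i-1}$ for $i\geq 1$. The only monomial $\omega_{\can}^{2r-i}\eta_{\can}^i$ which pairs non-trivially with $\xi$ is $\xi$ itself. Hence $G=\langle\xi,\xi\rangle F_r$, and
\[
\theta^{r+1}G=c_r\,f_y,\qquad c_r=(-1)^r\frac{(2r)!}{r!}\langle\xi,\xi\rangle\in\QQ^\times.
\]
Since $G$ is analytic on the open unit disc, Amice's theorem provides a locally analytic distribution $\delta$ on $\ZZ_p$ with $G(T)=\int(1+T)^s\,d\delta(s)$. The operator $\theta$ corresponds to multiplication by $s$, so $s^{r+1}\delta=c_r\,\mu_{f,y}$. The function $1-\frac1p\sum_\zeta\zeta^s$ is the characteristic function of $\ZZ_p^\times$. The right side of \eqref{eq:depletion} is therefore
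\[
\delta(\ZZ_p^\times)=c_r\int_{\ZZ_p^\times}s^{-r-1}\,d\mu_{f,y}(s)=c_r\,\ell_x(f).\qedhere
\]
\end{proof}

\subsection{Injectivity in small degree}

\begin{proof}[Proof of Theorem \ref{thm:inj}]
Suppose that $\sum_i c_i\kappa(x_i)$ has trivial localization, with $c_i\in\QQ_p$. Then $\sum_i c_i\lambda_{x_i}=0$. Since $\sigma$ fixes the $c_i$, equation \eqref{eq:sigma} gives
\[
\sum_i c_i\lambda_{\sigma x_i}=\sum_i c_i\lambda_{\sigma^2x_i}=0
\]
on $S_k(X,\QQ_p)$, and hence on $S_k(X,\CC_p)$. By Proposition \ref{prop:euler} we get $\sum_i c_i\ell_{x_i}=0$. Proposition \ref{prop:RR} now shows that all the $c_i$ vanish.
\end{proof}

We shall apply the theorem in the following form.

\begin{corollary}\label{cor:count}
Let $z_1,\dots,z_n\in\mathcal Z$ be linearly independent and fixed by $\sigma$, and suppose that the union of their supports has fewer than $r\nu/(6p)$ points. Then any basis of $S_k(X,\bar\QQ_p)$ contains at least $n$ forms $f$ such that $\lambda_{z_i}(f)\neq0$ for some $i$.
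\end{corollary}
\begin{proof}
By \eqref{eq:sigma}, each $\lambda_{z_i}$ belongs to $\Hom(S_k(X,\QQ_p),\QQ_p)$. These linear forms are independent over $\QQ_p$ by Theorem \ref{thm:inj}, and hence also over $\bar\QQ_p$. The matrix $(\lambda_{z_i}(f))_{i,f}$ thus has rank $n$, so at least $n$ of its columns are non-zero.
\end{proof}

\section{Rational CM cycles}\label{sec:rational}

From now on $(N,p)$ is admissible. We take $(N^+,N^-)=(1,N)$ in case (a) and $(N^+,N^-)=(N,1)$ in case (b). We define the cycles to which Corollary \ref{cor:count} will be applied, and count those of small degree.

\subsection{Traces of CM cycles}

Let $K$ be an imaginary quadratic field of discriminant $-D<-4$, class number $h_K$ and Hilbert class field $K_1$, which satisfies

\vspace{0.2cm}
\noindent (Heeg$_p$)\hspace{0.3cm} \emph{The primes dividing $N^-$ are inert in $K$, and the primes dividing $N^+p$ split in $K$.}
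\vspace{0.2cm}

Choose a CM point $x_K\in X(K_1)$ with CM by the maximal order of $K$. It is $p$-split. The group $\Gal(K_1/K)$ acts freely on such points and preserves their orientations at the primes dividing $N$, whereas complex conjugation $\rho$ reverses these orientations (see \cite[Sections 4.3 and 5.1]{EdV}; in case (b) the orientation is the choice of a prime of $K$ above $N$). Since $N>1$, the $2h_K$ conjugates of $x_K$ over $\QQ$ are distinct. Set
\[
y_K=\sum_{\tau\in\Gal(K_1/K)}\tau x_K,\qquad z_K=y_K+(-1)^r\rho\,y_K .
\]
These are non-zero elements of $\mathcal Z$, supported on $h_K$ and $2h_K$ points respectively. Both are fixed by $\sigma$, because $p$ splits in $K$. By (G), their images under $\kappa$ are the restrictions of the classes
\[
\cor_{K_1/K}\,\kappa(x_K)\in\HH^1_{\mathtt f}(K,J)\qquad\text{and}\qquad \cor_{K_1/\QQ}\,\kappa(x_K)\in\HH^1_{\mathtt f}(\QQ,J),
\]
which we continue to call $\kappa(y_K)$ and $\kappa(z_K)$. Thus $\kappa(z_K)=\cor_{K/\QQ}\,\kappa(y_K)$ is, up to a non-zero scalar, the Abel--Jacobi image of a sum of CM cycles defined over $\QQ$.

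\subsection{Counting fields}

\begin{lemma}\label{lem:fields}
For $B\geq 1$, let $\mathcal K(B)$ be the set of fields satisfying {\rm(Heeg$_p$)} with $4<D\leq B$. There are absolute constants $c_1,c_2>0$ such that
\begin{itemize}
\item[i)] $\sum_{K\in\mathcal K(B)}2h_K<B^{3/2}$;
\item[ii)] $|\mathcal K(B)|\geq c_1\,3^{-t(N)}B-c_2\,B^{1/2}(Np)^{1/4}(\log Np)^{1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
A reduced positive definite form $(a,b,c)$ with $4ac-b^2\leq B$ satisfies $-a<b\leq a\leq c$ and $3ac\leq B$. The number of such forms is at most
\[
\sum_{a\leq\sqrt{B/3}}2a\cdot\frac{B}{3a}\leq\frac{2}{3\sqrt3}B^{3/2}<\frac12B^{3/2},
\]
which proves i).

For ii), let $Q$ be the odd part of $Np$. We count only the square-free integers $D\leq B$ with $D\equiv3\pmod 8$. Then $2$ is inert in $K$, as required when $N$ is even; if $N=2$ in case (b), we use $D\equiv 7\pmod 8$ instead. The remaining conditions prescribe the Legendre symbol of $D$ at each prime dividing $Q$. The characteristic function of all these congruence conditions has the form
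\[
2^{-t(Q)-2}\sum_\chi\pm\chi(D),
\]
where $\chi$ runs over the $2^{t(Q)+2}$ real characters modulo $8Q$, and the principal character has the sign $+$. With $\mu$ the M\"obius function, we have for each $\chi$
\[
\sum_{D\leq B}\mu^2(D)\chi(D)=\sum_{a\leq\sqrt B}\mu(a)\chi(a^2)\sum_{n\leq B/a^2}\chi(n).
\]
If $\chi$ is not principal, the P\'olya--Vinogradov inequality bounds this by
\[
\ll\sum_{a\geq 1}\min\big(B/a^2,\ Q^{1/2}\log Q\big)\ll B^{1/2}Q^{1/4}(\log Q)^{1/2}.
\]
For the principal character the sum equals
\[
B\,\frac{\varphi(2Q)}{2Q}\prod_{q\nmid 2Q}(1-q^{-2})+O\big(2^{t(Q)}B^{1/2}\big).
\]
Since $Q$ is odd, $2^{-t(Q)}\varphi(Q)/Q\geq3^{-t(Q)}\geq3^{-t(N)-1}$. Discarding the value $D=3$ changes the count by at most $1$, and ii) follows.
\end{proof}

\section{The Selmer group}\label{sec:Selmer}

We now pass from non-vanishing to Selmer groups. Let $f$ be a newform of weight $k$ and level $N$, let $\varepsilon(f)$ be the sign of its functional equation, and let $\wp$ be the prime of its coefficient field determined by $\bar\QQ\subset\bar\QQ_p$. A subscript $f$ denotes the projection of a class from $J$ to $V_f$. We write $\Sh_\wp(f,K)$ for the $\wp$-primary Shafarevich--Tate group of \cite{Nek92, EdV}, the cokernel of the Abel--Jacobi map to the Selmer group.

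Up to a non-zero scalar, $\kappa(y_K)_f$ is the class called $y_0$ in those two papers. Their main theorems read as follows.

\begin{theorem}[{\cite[Theorem 1.1]{EdV} in case (a), \cite[Theorem 13.1]{Nek92} in case (b)}]\label{thm:Kol}
Let $(N,p)$ be admissible and let $K$ be as in Section \ref{sec:rational}. If $\kappa(y_K)_f\neq0$, then $\HH^1_{\mathtt f}(K,V_f)$ is the line spanned by $\kappa(y_K)_f$, complex conjugation acts on it by $-\varepsilon(f)$, and $\Sh_\wp(f,K)$ is finite.
\end{theorem}

\begin{corollary}\label{cor:Selmer}
If $\lambda_{z_K}(f)\neq0$, then $f$ satisfies assertions {\rm i), ii)} and {\rm iii)} of Theorem \ref{thm:main}, and $\Sh_\wp(f,K)$ is finite.
\end{corollary}
\begin{proof}
The logarithm is Hecke-equivariant, so $\kappa(z_K)_f\in\HH^1_{\mathtt f}(\QQ,V_f)$ has non-zero localization at $p$. This class is the corestriction of $\kappa(y_K)_f$, which is therefore non-zero, and Theorem \ref{thm:Kol} applies. Restriction identifies $\HH^1_{\mathtt f}(\QQ,V_f)$ with the subspace of the line $\HH^1_{\mathtt f}(K,V_f)$ fixed by complex conjugation. This subspace is non-zero, so it is the whole line and $\varepsilon(f)=-1$. Finally, $\HH^1_{\mathtt f}(\QQ_p,V_f)$ has dimension $1$, so the non-zero localization map is an isomorphism.
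\end{proof}

\section{Main result}

Recall that $k=2r+2\geq4$ and that $(N,p)$ is admissible. We have $\nu=\varphi(N)$ in case (a) and $\nu=N+1$ in case (b).

Choose a basis of $S_k(X,\bar\QQ_p)$ consisting of the newforms of level $N$ and a basis of the old subspace, and let $\delta_{\mathrm{old}}$ be the dimension of the latter. In case (a) there are no oldforms on $X$, so $\delta_{\mathrm{old}}=0$. In case (b),
\[
\delta_{\mathrm{old}}=2\dim S_k(\mathrm{SL}_2(\ZZ))\leq k/6\leq r .
\]

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $B=(r\nu/(6p))^{2/3}$ and consider the elements $z_K$ for $K\in\mathcal K(B)$. They are non-zero and have disjoint supports, since a CM point determines its CM field. Hence they are linearly independent. They are fixed by $\sigma$, and by Lemma \ref{lem:fields} i) the union of their supports has fewer than $B^{3/2}=r\nu/(6p)$ points.

By Corollary \ref{cor:count}, at least $|\mathcal K(B)|-\delta_{\mathrm{old}}$ newforms $f$ of level $N$ satisfy $\lambda_{z_K}(f)\neq0$ for some $K$. By Corollary \ref{cor:Selmer}, each of them has the properties i), ii) and iii).

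It remains to estimate this number. As $N\to\infty$ we have $\nu=N^{1+o(1)}$ and $3^{t(N)}=N^{o(1)}$. Since $p\leq N^{1/8}$,
\[
B\geq N^{7/12-o(1)}\qquad\text{and}\qquad(Np)^{1/4}\leq N^{9/32}.
\]
In Lemma \ref{lem:fields} ii), the ratio of the second term to the first is therefore at most
\[
N^{9/32-7/24+o(1)}=N^{-1/96+o(1)}.
\]
Also $\delta_{\mathrm{old}}\leq r<p\leq N^{1/8}$, which is negligible compared with $3^{-t(N)}B$. All these estimates are uniform in $r$ and $p$. Hence, for $N$ larger than an absolute constant,
\[
|\mathcal K(B)|-\delta_{\mathrm{old}}\ \geq\ \frac{c_1}{2}\,3^{-t(N)}\left(\frac{r\,\varphi(N)}{6p}\right)^{2/3}.\qedhere
\]
\end{proof}

When the field $K$ is fixed, Hecke translates of a single cycle take the place of the cycles $z_K$. The resulting bound is explicit, and needs no assumption on the size of $N$ or $p$.

\begin{theorem}\label{thm:fixedK}
Let $(N,p)$ be admissible, and let $K$ be an imaginary quadratic field of discriminant less than $-4$ satisfying {\rm(Heeg$_p$)}. Then $\kappa(y_K)_f\neq0$ for at least
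\[
\#\Big\{n\geq1:\ \gcd(n,Np)=1,\ \ n^2<\frac{r\nu}{6p\,h_K}\Big\}-\delta_{\mathrm{old}}
\]
newforms $f\in S_{2r+2}(\Gamma_0(N))$. For each of them, $\HH^1_{\mathtt f}(K,V_f)$ has dimension $1$ and $\Sh_\wp(f,K)$ is finite.
\end{theorem}
\begin{proof}
Let $\mathcal N$ be the set of integers in the statement. We may assume that it is not empty, and we let $n_0$ be its largest element. For $n\in\mathcal N$, the divisor $T_ny_K$ is effective and fixed by $\sigma$. It is supported on CM points of conductor dividing $n$, which are $p$-split. It contains a point of conductor exactly $n$, because the order of conductor $n$ is a sublattice of index $n$ in the maximal order of $K$. Looking at the largest $n$ that occurs in a linear relation, we see that the elements $T_ny_K\in\mathcal Z$ are linearly independent.

The correspondence $T_n$ has degree $\sum_{a\mid n}a$. The number of points in the union of the supports is thus at most
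\[
h_K\sum_{n\leq n_0}\ \sum_{a\mid n}a=h_K\sum_{a\leq n_0}a\lfloor n_0/a\rfloor\leq h_K\,n_0^2<\frac{r\nu}{6p}.
\]
By Corollary \ref{cor:count}, at least $|\mathcal N|-\delta_{\mathrm{old}}$ newforms $f$ satisfy $\kappa(T_ny_K)_f\neq0$ for some $n$. By (H),
\[
\kappa(T_ny_K)_f=n^{-r}a_n(f)\,\kappa(y_K)_f,
\]
so $\kappa(y_K)_f\neq0$ for these forms. The last assertion follows from Theorem \ref{thm:Kol}.
\end{proof}

For fixed $r$, $p$ and $K$, this bound is $N^{1/2-o(1)}$. It already gives information at small levels. Take $r=1$, $N=11\cdot13$, $K=\QQ(\sqrt{-67})$ and $p=17$. Then $11$ and $13$ are inert in $K$, $17$ splits, $h_K=1$ and $r\nu/(6p)=120/102>1$. So the hypothesis of \cite[Theorem 1.1]{EdV} holds for some newform of weight $4$ and level $143$ at some prime above $17$.

\begin{remark}\label{rmk:exponent}
The exponent $2/3$ reflects the size of class numbers. The cycle $z_K$ is supported on about $\sqrt D$ fibres, so a set of about $N$ fibres can hold only about $N^{2/3}$ of these cycles. A positive proportion of newforms would follow from the linear independence of the $\lambda_{z_K}$ for a set of fields of size comparable to $N$. That is beyond the range of Proposition \ref{prop:RR}.
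\end{remark}

\end{document}
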